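\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{question}{Question}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{theorem*}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{corollary*}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\Gamma}
\newcommand{\AG}{A_\Gamma}
\newcommand{\WG}{W_\Gamma}
\newcommand{\tA}{\widetilde A}
\newcommand{\tW}{\widetilde W}
\newcommand{\cO}{\mathcal O}
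\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ul}{\underline}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Artin groups are virtually bi-orderable and virtually residually $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{20F36 (primary), 20E26, 20F60, 20F55, 17B67 (secondary).}
\keywords{Artin groups, Artin monoids, residual properties, orderable groups.}

\begin{abstract}
We show that every finitely generated Artin group has a single finite index subgroup which is residually a finite $p$-group for all primes $p$ at once. It follows that Artin groups are virtually bi-orderable and virtually residually nilpotent, and that their automorphism groups are virtually torsion-free.

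The proof starts from an action of the group on sequences in a unipotent Kac--Moody group, in which the Artin monoid is the set of elements preserving the functions of the past. We convert this action into finitely supported solutions of the Yang--Baxter equations of the root system. We then make these solutions periodic, using one fixed subgroup of the Coxeter group for every prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a simple graph on a finite set $S$, with each edge $\{s,t\}$ labelled by an integer $m_{st}\geq 2$, and put $m_{st}=\infty$ for the other pairs. The \emph{Artin group} of $\G$ is
\[
\AG=\langle S\mid \underbrace{sts\ldots}_{m_{st}}=\underbrace{tst\ldots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\rangle .
\]
Making each generator an involution gives the \emph{Coxeter group} $\WG$, and the kernel of $\AG\to\WG$ is the \emph{pure} Artin group. The positive words form the \emph{Artin monoid} $\AG^+$, which embeds in the group by a theorem of Paris \cite{Par02}. We say that $\AG$ has \emph{finite type} if $\WG$ is finite.

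In finite type the pure Artin group has finite index, and it resembles a free group in several ways. It has many nilpotent quotients, it carries a total order invariant under multiplication on both sides, and roots in it are unique. In infinite type the pure Artin group has infinite index, so it is not clear which subgroup of finite index, if any, should have these properties. The goal of this paper is to find one.

Boyd, Charney and Morris-Wright \cite{BCMW} proposed to study a general Artin group through the geometry of its monoid, and in particular through the way translates of the monoid cover the Deligne complex. We follow this suggestion. Our first step is to show that certain unions of translates of $\AG^+$ are connected.

\subsection{The main theorem}

A group is \emph{residually $p$} if each non-trivial element survives in a quotient which is a finite $p$-group. It is \emph{bi-orderable} if it has a total order invariant under left and right multiplication.

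\begin{theorem*}{\ref{thm:main}}
Every Artin group $\AG$ has a normal subgroup $A_0$ of finite index, containing the pure Artin group, which is residually $p$ for every prime $p$.
\end{theorem*}

The point to note is that $A_0$ does not depend on $p$. Such a statement follows neither from residual finiteness nor from linearity. For example, $SL_3(\Z)$ is linear but has no subgroup of this kind. It is this uniformity that gives the first corollary.

\begin{corollary*}{\ref{cor:order}}
Every Artin group is virtually bi-orderable. There is an integer $k\geq1$, depending only on $\G$, such that $g^n=h^n$ with $n\neq0$ implies $g^k=h^k$. If $g$ has infinite order and $g^a$ is conjugate to $g^b$, then $|a|=|b|$.
\end{corollary*}

\begin{corollary*}{\ref{cor:aut}}
Every Artin group is residually finite and Hopfian. The group $\Aut(\AG)$ is virtually residually $p$ for each prime $p$, and is virtually torsion-free.
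\end{corollary*}

\subsection{The monoid and the Yang--Baxter equations}

We map $\AG$ to an Artin group whose labels are all $2$ or $3$, and let $U$ be the unipotent group of the corresponding Kac--Moody algebra. Then $\AG$ acts by polynomial maps on the set $U^\Z$ of sequences $(u_j)$. Write $\cO_{\leq0}$ for the polynomial functions which depend only on the terms $u_j$ with $j\leq0$.

\begin{theorem*}{\ref{thm:monoid}}
An element of $\AG$ carries $\cO_{\leq0}$ into itself if and only if it lies in $\AG^+$.
\end{theorem*}

Nilpotent quotients of the pure Artin group can be read off from this action. To obtain quotients of a finite index subgroup, we need them in a special form. We attach to each root $\beta$ an element $R_\beta$ of a nilpotent group, which records a crossing of the wall of $\beta$ and does not depend on where the wall is crossed. All but finitely many $R_\beta$ are trivial. Theorem~\ref{thm:yb} says that such families detect every pure element. Since $R_\beta$ depends on $\beta$ alone, a family can be repeated periodically along a deep enough subgroup of the Coxeter group.

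\subsection{Motivation and earlier work}

Artin groups of finite type are linear \cite{Big01,Kra02,CW02,Dig03}. Their pure subgroups are residually torsion-free nilpotent \cite{FR88,Mar12}, as are right-angled Artin groups \cite{DK92}. So Theorem~\ref{thm:main} was known in these cases. Residual finiteness has been proved for other classes, such as even groups of FC-type \cite{BMP19} and many $2$-dimensional groups \cite{Jan22}. The possibility that all Artin groups are residually finite and virtually residually $p$ is raised in \cite{ELM26}.

Two recent preprints \cite{OAI26a,OAI26b} prove the $K(\pi,1)$ conjecture, the parabolic intersection conjecture and the solvability of the word problem for all Artin groups. We do not use their results. However, the strategy of Section~\ref{sec:monoid}, which is to measure the top layer of an object and then lower paths in which that measurement is large, follows theirs. They work with complexes over a zigzag algebra, while we work with polynomials and a convex function on the Tits cone.

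The other ingredients have the following sources. The action on $U^\Z$ is modelled on the braid group action on Stokes data \cite{DKP92,Boa02}, and on the braid symmetries of bosonic extensions \cite{KKOP24}, which are faithful in finite type \cite{KKOP25}. The reduction to labels $2$ and $3$ is a variant of the foldings in \cite{Cri99,Par02,HL24}. Our Yang--Baxter equations are the relations of the pure virtual braid and Artin groups \cite{BEER06,BPT23}. The subgroup of the Coxeter group used in Section~\ref{sec:main} is of the kind introduced by Haglund and Wise \cite{HW10}, and the periodic repetition is suggested by their canonical completion.

\subsection{Discussion and further questions}

Our method falls short of two natural strengthenings. The nilpotency class of the $p$-group which we use to detect a given element is not bounded independently of $p$. We therefore leave the following open.

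\begin{question}
Is every Artin group virtually residually torsion-free nilpotent?
\end{question}

Each of our families is supported on finitely many walls, and no single one is faithful. A faithful linear representation would seem to need a periodic family which is non-trivial on every wall.

\begin{question}
Is every Artin group linear?
\end{question}

\subsection{Outline}
Section~\ref{sec:background} recalls what we need about Artin monoids, Tits cones and Kac--Moody algebras. The action on sequences is defined in Section~\ref{sec:action}, and in Section~\ref{sec:monoid} we show that it detects the monoid. Section~\ref{sec:yb} constructs the Yang--Baxter families. In Section~\ref{sec:main} we make them periodic and prove the main theorem and its corollaries.

\section{Background}\label{sec:background}

\subsection{Artin groups and monoids}

From now on we write $A=\AG$ and $W=\WG$, and $A^+$ is the submonoid of $A$ generated by $S$. The length of positive words extends to a homomorphism $A\to\Z$, so $A^+$ contains no non-trivial unit. All reduced words for $w\in W$ represent the same element $\ul w\in A^+$. A subset of $A$ is \emph{connected} if it spans a connected subgraph of the Cayley graph, whose edges join $g$ to $gs$.

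For $T\subseteq S$, the subgroup $A_T$ is the Artin group of the subgraph on $T$ \cite{vdL83}. We call $T$ \emph{spherical} if $W_T$ is finite. For $m_{st}<\infty$, let $\Delta_{st}$ be the alternating product of length $m_{st}$.

\begin{lemma}[\cite{BS72}]\label{lem:garside}
Let $T$ be spherical. For $g,g'$ in one coset of $A_T$, the sets $gA_T^+$ and $g'A_T^+$ intersect, and both are contained in $g_0A_T^+$ for some $g_0$. For distinct $s,t\in T$ we have $A_T^+s\cap A_T^+t=A_T^+\Delta_{st}$.
\end{lemma}

\subsection{The Tits cone}\label{sub:tits}

The facts in this subsection can be found in \cite{Bou68,Dav08}. Let $V$ have basis $(\alpha_s)_{s\in S}$ and the symmetric form with $(\alpha_s,\alpha_s)=2$ and $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. Put $\alpha_s^\vee=(\alpha_s,\cdot)\in V^*$. Then $W$ acts on $V^*$ by $s\lambda=\lambda-\lambda(\alpha_s)\alpha_s^\vee$. The translates of the chamber
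\[
C=\{y\in V^*\mid y(\alpha_s)\geq0\text{ for all }s\}
\]
cover a convex cone, the \emph{Tits cone}. For $y\in C$ and $w\in W$, the difference $y-wy$ is a non-negative combination of the $\alpha_s^\vee$.

Each point $\lambda$ of the Tits cone has a unique \emph{standard form} $\lambda=wy$. Here $y\in C$, the stabiliser of $y$ is $W_T$ with $T=\{s\mid y(\alpha_s)=0\}$, and $w$ is shortest in $wW_T$. We call $T$ the \emph{type} of $\lambda$ and $|T|$ its \emph{rank}. For $s\in S$ there are three cases.
\begin{itemize}
\item If $\lambda(\alpha_s)<0$, then $sw$ is shorter than $w$, and $(sw)y$ is a standard form.
\item If $\lambda(\alpha_s)>0$, then $sw$ is longer than $w$, and $(sw)y$ is a standard form.
\item If $\lambda(\alpha_s)=0$, then $sw=wt$ for some $t\in T$, and hence $s\ul w=\ul w\,t$.
\end{itemize}

\subsection{Kac--Moody algebras}\label{sub:km}

Our reference is \cite{Kac90}. Consider a simple graph with finite vertex set $I$, regarded as a Dynkin diagram. Let $\tA$ be the Artin group with generators $\sigma_i$, where adjacent vertices have label $3$ and all other pairs have label $2$. Let $\tW$ be its Coxeter group, with generators $r_i$. The root lattice $Q$ has basis $(\beta_i)_{i\in I}$ and carries the Cartan form. Let $\Phi=\tW\{\beta_i\}$ be the set of real roots, and write $r_\beta$ for the reflection in $\beta\in\Phi$.

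If $\beta,\gamma\in\Phi$ and $(\beta,\gamma)\in\{0,-1\}$, then some element of $\tW$ takes both $\beta$ and $\gamma$ to simple roots. Indeed, $r_\beta$ and $r_\gamma$ generate a finite group, which lies in a finite parabolic subgroup of rank two.

Let $\fg=\bigoplus_\gamma\fg_\gamma$ be the derived Kac--Moody algebra over $\Q$, with generators $e_i,f_i$. The automorphisms
\[
\tau_i=\exp(\operatorname{ad}e_i)\exp(-\operatorname{ad}f_i)\exp(\operatorname{ad}e_i)
\]
define an action $g\mapsto\tau_g$ of $\tA$ on $\fg$, which permutes the root spaces through $\tW$. We write $\tau_w$ for $\tau_{\ul w}$. The Chevalley involution $\omega$, given by $e_i\leftrightarrow-f_i$, commutes with every $\tau_g$ and agrees with $\tau_i$ on $e_i$ and $f_i$.

For a commutative $\Q$-algebra $\Lambda$, let $U(\Lambda)$ be $\prod_{\gamma>0}\fg_\gamma\otimes\Lambda$ with the Baker--Campbell--Hausdorff product, and put $U=U(\Q)$. Each set of positive roots which is closed under addition gives a subgroup. If such a set is partitioned into two closed sets, then its group factors uniquely as the product of their groups, in either order, and the factors are polynomial functions of the product. The same holds for any nilpotent Lie algebra graded by roots.

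The ring $\cO(U)$ of polynomial functions on $U$ is graded by non-negative combinations of the $\beta_i$. Linear functions on $\fg_\gamma$ have \emph{weight} $\gamma$, and each weight space is finite dimensional. The element $e_i$ acts on $\cO(U)$ by infinitesimal left translation, right translation and conjugation. Each of these operators lowers weights by $\beta_i$.

For $I'\subseteq I$, the positive roots not supported on $I'$ give a normal subgroup $U'$ of $U$. For $i\in I'$, the adjoint action of the subalgebra $\mathfrak{sl}_2$ generated by $e_i,f_i$ induces a locally finite action on $\cO(U')$. We record what $\mathfrak{sl}_2$-theory says about it.

\begin{lemma}\label{lem:sl2}
Let $0\neq\varphi\in\cO(U')$ have weight $\mu$, and put $k=(\mu,\beta_i)$. If $k>0$ then $e_i^k\varphi\neq0$. If $k=0$ and $e_i\varphi=0$, then $\varphi$ is fixed by $\tau_i$.
\end{lemma}

\section{Definition of the action}\label{sec:action}

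We first define the action for $\tA$, and then pull it back to an arbitrary Artin group.

For $w\in\tW$, let $U_w$ and $U^w$ be the subgroups of $U$ given by the positive roots $\gamma$ with $w\gamma<0$ and with $w\gamma>0$ respectively.

\begin{definition}
Let $X=U^\Z$. Given $u\in X$ and $w\in\tW$, factor each term as $u_j=v_ja_j$ with $v_j\in U^w$ and $a_j\in U_w$. Define $\Sigma_w(u)\in X$ by
\[
\Sigma_w(u)_j=\omega\tau_w(a_{j-1})\cdot\tau_w(v_j).
\]
\end{definition}

The two factors on the right range over $U_{w^{-1}}$ and $U^{w^{-1}}$. Hence $\Sigma_w$ is a bijection, and $\Sigma_w(u)_j$ carries the same information as the pair $(a_{j-1},v_j)$. The definition also makes sense on $U(\Lambda)^\Z$.

\begin{lemma}
There is an action of $\tA$ on $X$ in which $\ul w$ acts as $\Sigma_w$.
\end{lemma}

\begin{proof}
It suffices to show that $\Sigma_{r_i}\Sigma_w=\Sigma_{w'}$ when $w'=r_iw$ is longer than $w$. In this case $\beta=w^{-1}\beta_i$ is positive. Write $v_j=v_j'c_j$ with $v_j'\in U^{w'}$ and $c_j\in\exp\fg_\beta$, so that $c_ja_j\in U_{w'}$. Then
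\[
\Sigma_w(u)_j=\big(\omega\tau_w(a_{j-1})\,\tau_w(v_j')\big)\cdot\tau_w(c_j)
\]
is the factorisation in $U^{r_i}U_{r_i}$. Applying $\Sigma_{r_i}$ gives $\omega\tau_{w'}(c_{j-1}a_{j-1})\,\tau_{w'}(v_j')$, which is $\Sigma_{w'}(u)_j$.
\end{proof}

Now let $\G$ be arbitrary. For each pair $e=\{s,t\}$ with $m_{st}\geq3$ we choose a symmetric matrix $B_e$ of zeros and ones, indexed by a set $F_e$. If $m_{st}$ is finite, it is the adjacency matrix of a path with $m_{st}-1$ vertices. If $m_{st}=\infty$, it is the $2\times2$ matrix of ones. In both cases $B_e$ has a positive eigenvector $\kappa_e$ with eigenvalue $-(\alpha_s,\alpha_t)$.

Put $F=\prod_eF_e$, $I=S\times F$ and $I_s=\{s\}\times F$. Join $(s,a)$ to $(t,b)$ when $e=\{s,t\}$ is one of our pairs, $B_e(a_e,b_e)=1$, and $a,b$ agree in all other coordinates. This is the Dynkin diagram we use for the rest of the paper.

No two vertices of $I_s$ are adjacent. If $2\leq m_{st}<\infty$, then $I_s\cup I_t$ spans a disjoint union of paths with $m_{st}-1$ vertices, alternating between $I_s$ and $I_t$. By \cite[Lemma 5.8]{BS72}, the rule $s\mapsto\prod_{i\in I_s}\sigma_i$ therefore defines a homomorphism
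\[
\iota\colon A\to\tA .
\]
It induces a homomorphism $W\to\tW$, written $w\mapsto\tilde w$. We let $A$ act on $X$ through $\iota$.

For $i=(s,a)$ put $\kappa_i=\prod_e\kappa_e(a_e)$, and define $\pr\colon Q\to V$ by $\pr(\beta_i)=\kappa_i\alpha_s$. The eigenvector equations give
\begin{equation}\label{eq:pr}
(\pr\mu,\alpha_s)=\sum_{i\in I_s}\kappa_i(\mu,\beta_i)\qquad(\mu\in Q).
\end{equation}
It follows that $\pr(\tilde w\mu)=w\pr(\mu)$. If $sw$ is longer than $w$, then $w^{-1}\alpha_s$ is positive, and so $\tilde w^{-1}\beta_i$ is positive for all $i\in I_s$. Thus reduced words map to reduced words, and $\ul w\in A$ acts as $\Sigma_{\tilde w}$.

We abbreviate $U_{\tilde s},U^{\tilde s},\tau_{\tilde s}$ to $U_s,U^s,\tau_s$. The subgroup $U^s$ is normal in $U$, and a generator acts by
\begin{equation}\label{eq:gen}
(su)_j=a_{j-1}\,\tau_s(v_j),\qquad\text{where }u_j=v_ja_j\in U^sU_s .
\end{equation}

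By a \emph{polynomial} on $X$ we mean a polynomial function of finitely many terms $u_j$. The group $A$ acts on polynomials on the right, by $fg=f\circ g$. Let $\cO_{\leq J}$ be the ring of polynomials involving only the terms with $j\leq J$.

\begin{lemma}\label{lem:descent}
Let $f\in\cO_{\leq J}$ and $w\in W$. Then $f\ul w\in\cO_{\leq J}$. Moreover, $f\ul w^{-1}\in\cO_{\leq J}$ if and only if $f$ is unchanged when $u_J$ is multiplied on the right by $U_{\tilde w}$.
\end{lemma}

\begin{proof}
The terms $\Sigma_{\tilde w}(u)_j$ with $j\leq J$ determine, and are determined by, the terms $u_j$ with $j<J$ together with the coset $u_JU_{\tilde w}$.
\end{proof}

\section{Detecting the monoid in an arbitrary Artin group}\label{sec:monoid}

Let $f_0(u)$ be the sum over $i\in I$ of the $e_i$-coordinates of $u_0$. The aim of this section is the following.

\begin{theorem}\label{thm:monoid}
For $g\in A$ the following are equivalent: $g\in A^+$; \ $\cO_{\leq0}\,g\subseteq\cO_{\leq0}$; \ $f_0g\in\cO_{\leq0}$.
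\end{theorem}

For a non-zero polynomial $f$ and an integer $J$, put
\[
\cU_J=\{g\in A\mid fg\in\cO_{\leq J}\}.
\]
By Lemma~\ref{lem:descent}, this set is a union of translates $gA^+$ of the monoid.

\begin{lemma}\label{lem:meet}
\begin{enumerate}[(a)]
\item If $s\neq t$ and $gs^{-1},gt^{-1}\in\cU_J$, then $g\ul w^{-1}\in\cU_J$ for all $w\in W_{\{s,t\}}$.
\item If $T$ is spherical and $g,g'\in\cU_J$ lie in one coset of $A_T$, then $g,g'\in hA_T^+$ for some $h\in\cU_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:descent}, $fg$ is killed by the right translations $e_i$ in the variable $u_J$, for $i\in I_s\cup I_t$. These generate a Lie algebra containing that of $U_{\tilde w}$, so the same lemma applies to $w$.

(b) By Lemma~\ref{lem:garside}, choose $g_0$ with $g,g'\in g_0A_T^+$, and choose $a\in gA_T^+\cap g'A_T^+$. On the set $\cU_J\cap g_0A_T^+$, write $h\to hs^{-1}$ whenever $s\in T$ and both elements lie in the set. This relation is terminating. It is locally confluent, because if $h\to hs^{-1}$ and $h\to ht^{-1}$, then $h\Delta_{st}^{-1}$ lies in the set by (a) and Lemma~\ref{lem:garside}. By Newman's lemma it is confluent. Since $a$ reduces to both $g$ and $g'$, they have a common reduct $h$.
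\end{proof}

Theorem~\ref{thm:monoid} is a consequence of the next proposition. We give this deduction first, and the proof of the proposition occupies the remainder of the section.

\begin{proposition}\label{prop:connected}
Any two elements of $\cU_J$ are joined by a path in $\cU_J$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:monoid}]
Take $f=f_0$. By Lemma~\ref{lem:descent}, we need only show that $\cU_0\subseteq A^+$. Since $\cU_0$ is connected, it is enough to prove the following: if $a\in A^+$ and $as^{-1}\in\cU_0$, then $as^{-1}\in A^+$.

We use induction on the length of $a$. The case $a=1$ does not occur, because $f_0$ is not invariant under $U_s$. So $at^{-1}\in A^+$ for some $t$, and we may assume that $t\neq s$. By Lemma~\ref{lem:meet}(a), the elements
\[
at^{-1},\quad at^{-1}s^{-1},\quad at^{-1}s^{-1}t^{-1},\quad\ldots
\]
with at most $m_{st}$ inverse letters lie in $\cU_0$. By induction they lie, one after another, in $A^+$. Hence $m_{st}$ is finite and $a\Delta_{st}^{-1}\in A^+$, which gives $as^{-1}\in A^+$.
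\end{proof}

\subsection{A convex function on the Tits cone}

Fix $f$ and $J$, and let $g\in\cU_J$. A \emph{slice} of $fg$ is a function of $u_J$ obtained by fixing all the other terms. Let $\cM_g$ be the smallest graded subspace of $\cO(U)$ which contains the slices of $fg$ and is stable under left translation. It is finite dimensional and contains the constants. Define
\[
d_g(\lambda)=\max\{\lambda(\pr\mu)\mid\mu\text{ is a weight of }\cM_g\}\qquad(\lambda\in V^*).
\]
This function is convex and non-negative. It vanishes on $C$ if $g\in\cU_{J-1}$, and otherwise it is positive on the interior of $C$.

\begin{lemma}\label{lem:local}
Let $g\in\cU_J$.
\begin{enumerate}[(a)]
\item If $\lambda(\alpha_s)\geq0$, then $d_{gs}(\lambda)=d_g(s\lambda)$.
\item If $\lambda(\alpha_s)\geq0$, then $d_{gs}(\lambda)\leq d_{gs}(s\lambda)$.
\item Let $3\leq m_{st}<\infty$, and put $d=d_{gts}$ and $\xi=\alpha_t^\vee+\cos(\pi/m_{st})\alpha_s^\vee$. Suppose that $z(\alpha_s)=z(\alpha_t)=0$, and that $d(z\pm c\alpha_s^\vee)\leq d(z)$ for some $c>0$ and both signs. Then $d(z+\epsilon\xi)\leq d(z)$ for small $\epsilon>0$.
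\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:gen}, the slices of $fgs$ are the functions $va\mapsto\varphi(a'\tau_s(v))$, where $\varphi$ is a slice of $fg$ and $a'\in U_s$. They are right invariant under $U_s$, so we view them as functions on $U^s$. Left translation by $U_s$ then becomes conjugation. Put
\[
\cM^\circ=\{(\varphi|_{U^s})\circ\tau_s\mid\varphi\in\cM_g\}.
\]
Since $U=U_sU^s$, this is the smallest graded subspace of $\cO(U^s)$ which contains the slices of $fgs$ and is stable under left translation by $U^s$. Hence $\cM_{gs}$ is spanned by the $U_s$-conjugates of $\cM^\circ$.

Conjugation only subtracts roots $\beta_i$ with $i\in I_s$ from weights. As $\lambda(\alpha_s)\geq0$, the number $d_{gs}(\lambda)$ is therefore the maximum of $\lambda\circ\pr$ on the weights of $\cM^\circ$. This is the maximum of $s\lambda\circ\pr$ on the weights of $\cM_g|_{U^s}$, and so it is at most $d_g(s\lambda)$.

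Conversely, let $0\neq\varphi\in\cM_g$ have weight $\mu$. Some left $U_s$-translate of $\varphi$ has non-zero restriction to $U^s$. So $\cM_g|_{U^s}$ has a weight in $\mu-\sum_{i\in I_s}\N\beta_i$. Since $(s\lambda)(\alpha_s)\leq0$, this gives the reverse inequality.

(b) The space $\cM_{gs}\subseteq\cO(U^s)$ is stable under the adjoint action of $e_i$ for $i\in I_s$. If $\mu$ is one of its weights, then by Lemma~\ref{lem:sl2} so is
\[
\mu'=\mu-\sum_{i\in I_s}\max\{0,(\mu,\beta_i)\}\,\beta_i .
\]
Now $\tilde s\mu-\mu'\in\sum_{i\in I_s}\N\beta_i$, so $(s\lambda)(\pr\mu')\geq(s\lambda)(\pr\tilde s\mu)=\lambda(\pr\mu)$.

(c) Let $\cM'$ be the sum of the weight spaces of $\cM_{gts}$ on which $z(\pr\mu)=d(z)$. By hypothesis these weights satisfy $(\pr\mu,\alpha_s)=0$. It suffices to show that they also satisfy $(\pr\mu,\alpha_t)\leq0$.

For $i\in I_s\cup I_t$, the left translation $e_i$ preserves $\cM'$ and changes $(\pr\mu,\alpha_s)$ by a non-zero amount. It therefore kills $\cM'$. Hence restriction embeds $\cM'$ in $\cO(U')$, where $U'$ is the normal subgroup attached to $I'=I_s\cup I_t$ in Section~\ref{sub:km}. By Lemma~\ref{lem:descent}, the functions in $\cM_{gts}$ are right invariant under $U_{\tilde t\tilde s}$. Together these facts show that $\cM'$ is killed by the adjoint action of $e_i$ for $i\in I_s$, and of $\tau_s(e_k)$ for $k\in I_t$.

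By Lemma~\ref{lem:sl2}, the weights of $\cM'$ satisfy $(\mu,\beta_i)\leq0$ for $i\in I_s$. By \eqref{eq:pr} equality holds for each such $i$, so $\tau_s$ fixes $\cM'$ pointwise. Thus $\cM'$ is killed by $e_k$ for $k\in I_t$. Lemma~\ref{lem:sl2} and \eqref{eq:pr} now give $(\pr\mu,\alpha_t)\leq0$.
\end{proof}

Applying (a) along a reduced word, we obtain
\begin{equation}\label{eq:chamber}
d_g(wy)=d_{g\ul w}(y)\qquad(w\in W,\ y\in C).
\end{equation}

We will minimise $d_g$ over a convex set which avoids the faces of non-spherical type. Define $\rho\in V^*$ by $\rho(\alpha_s)=1$ for all $s$, and put
\[
\rho^-=\rho-\sum_s\R_{\geq0}\,\alpha_s^\vee,\qquad K=C\cap\rho^-,\qquad\Omega=WK .
\]
The set $\Omega$ is convex, since it is the intersection of the Tits cone with all the sets $w\rho^-$.

Each point $y\in K$ has spherical type $T$. To see this, write $y=\rho-(x,\cdot)$ where $x$ has non-negative coordinates, and let $x_T$ be the part of $x$ supported on $T$. Then $(x_T,\alpha_t)\geq1$ for all $t\in T$. This forces the form to be positive definite on the span of these $\alpha_t$ \cite[Chapter 4]{Kac90}.

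\begin{definition}
The \emph{height} of $g\in\cU_J$ is $\eta(g)=\inf_\Omega d_g$.
\end{definition}

\begin{lemma}\label{lem:height}
The infimum is attained, and the set of all heights is well-ordered. For $g\in\cU_J$ and $s\in S$ we have $\eta(g)\leq\eta(gs)$.
\end{lemma}

\begin{proof}
Each $d_h$ is the maximum of finitely many linear functions and is bounded below, so it attains a minimum on the polyhedron $K$. By Higman's lemma \cite{Hig52}, any infinite sequence of finite subsets of $\N^I$ has two terms such that each element of the earlier one is coordinatewise at most some element of the later one. Apply this to the sets of weights of the spaces $\cM_h$. It shows that the numbers $\min_Kd_h$ contain no infinite strictly decreasing sequence. The first two assertions now follow from \eqref{eq:chamber}.

By Lemma~\ref{lem:local}(b), $d_{gs}$ attains its minimum on $\Omega$ at a point with $\lambda(\alpha_s)\geq0$. Then $\eta(g)\leq d_g(s\lambda)=\eta(gs)$.
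\end{proof}

\subsection{Lowering paths}

\begin{lemma}\label{lem:lower}
If two elements of height less than $r$ are joined in $\cU_J$ by a path of height at most $r$, then they are joined in $\cU_J$ by a path of height less than $r$.
\end{lemma}

\begin{proof}
Call $g\in\cU_J$ \emph{low} if $\eta(g)<r$, and fix a component $\cL$ of the set of low elements. By Lemmas~\ref{lem:meet}(b) and~\ref{lem:height}, the low elements in any coset of a spherical $A_T$ lie in a single component.

For $g\in\cU_J$ let $Z_g$ be the convex set $\{\lambda\in\Omega\mid d_g(\lambda)\leq r\}$. If $\lambda\in Z_g$ has standard form $wy$ and type $T$, put $D(g,\lambda)=g\ul wA_T$. This is a vertex of the Deligne complex. We say that $\lambda$ is \emph{good for $g$} if $D(g,\lambda)$ meets $\cL$. We make three observations.
\begin{enumerate}
\item Let $g\in\cU_J$ and $\lambda(\alpha_s)\geq0$. Then $\lambda\in Z_{gs}$ if and only if $s\lambda\in Z_g$, and in that case $D(gs,\lambda)=D(g,s\lambda)$. This follows from Lemma~\ref{lem:local}(a) and the three cases in Section~\ref{sub:tits}.
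\item If $g$ is low and $Z_g$ contains a point with $\lambda(\alpha_s)<0$, then $gs$ is low. Indeed, by convexity $d_g<r$ at some points arbitrarily near $\lambda$, and Lemma~\ref{lem:local}(a) applies to them. Repeating this along a reduced word for $w$, we see that $g$ and $g\ul w$ lie in the same component of the low set. So for low $g$, a point of $Z_g$ is good if and only if $g\in\cL$.
\item If $\lambda'\in Z_g$ is close to $\lambda\in Z_g$, then $D(g,\lambda')\subseteq D(g,\lambda)$. So the good points form a closed subset of $Z_g$.
\end{enumerate}

\textbf{Claim}: the good points also form an open subset of $Z_g$.

Given the claim, either all points of $Z_g$ are good or none are. If $g$ and $gs$ both have height at most $r$, then by Lemma~\ref{lem:local}(b) the set $Z_{gs}$ contains a point with $\lambda(\alpha_s)\geq0$. By (1), the same alternative holds for $g$ and for $gs$. It is thus constant along any path of height at most $r$, and the lemma follows from (2).

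We prove openness at a good point by induction on its rank $n$. By (3) and the inductive hypothesis, goodness propagates along any path in $Z_g$ whose points all have rank less than $n$. Applying (1) along the standard form of our good point, we may assume that it lies in $K$. Let $T$ be its type, and put
\[
\cN=\{\lambda\in\Omega\mid\lambda(w\alpha_s)>0\text{ for all }w\in W_T,\ s\notin T\}.
\]
This is a convex $W_T$-invariant neighbourhood of the point in $\Omega$. Every point of $\cN$ which is not fixed by $W_T$ has rank less than $n$.

Since $gA_T$ meets $\cL$, Lemmas~\ref{lem:meet}(b) and~\ref{lem:height} give $h\in\cL$ with $g\in hA_T^+$. We show, by a second induction on the length of $b\in A_T^+$, that every $\lambda\in Z_{hb}\cap\cN$ is good for $hb$. If $hb$ is low, then it lies in $\cL$ and (2) applies. This covers the case $b=1$. So assume that $hb$ is not low, which means that $d_{hb}=r$ on $Z_{hb}$.

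Call $s$ a \emph{last letter} if $b\in A_T^+s$. If $\lambda(\alpha_s)\geq0$ for some last letter, then $\lambda$ is good by (1) and the second induction. So suppose that $\lambda(\alpha_s)<0$ for every last letter, and fix one such $s$. By Lemma~\ref{lem:local}(b) we have $s\lambda\in Z_{hb}\cap\cN$, and this point is good by the previous case. If the segment from $s\lambda$ to $\lambda$ contains no point fixed by $W_T$, then goodness propagates along it and we are done.

Otherwise the midpoint $z$ of this segment is fixed by $W_T$, and $\lambda=z-c\alpha_s^\vee$ with $c>0$. Then $\lambda(\alpha_t)\geq0$ for all $t\in T\smallsetminus\{s\}$, so $s$ is the only last letter. Write $b=b's^k$ with $b'\in A_T^+$ and $k$ maximal. Using parts (a) and (b) of Lemma~\ref{lem:local} alternately, we find that
\[
z\pm c\alpha_s^\vee\in Z_{hb's^j}\quad(1\leq j\leq k),\qquad\lambda\in Z_{hb'} .
\]
If $b'=1$, then $k$ applications of (2) show that $hb$ is low, contrary to assumption. Hence $b'=b''t$ with $t\in T\smallsetminus\{s\}$. Since $t$ is not a last letter of $b$, we have $m_{st}\geq3$.

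By Lemma~\ref{lem:local}(a), the functions $d_{hb}$ and $d_{hb''ts}$ agree on the wall of $\alpha_s$. In particular $d_{hb''ts}(z)=r$, so Lemma~\ref{lem:local}(c) applies. As $\xi(\alpha_s)=0$, it gives $d_{hb}(z+\epsilon\xi)\leq r$ for small $\epsilon>0$.

The convex hull of the $W_{\{s,t\}}$-orbit of $\lambda$ is a polygon in $\cN$ with centre $z$. It spans the plane $z+\R\alpha_s^\vee+\R\alpha_t^\vee$, so it contains $z+\epsilon\xi$ for small $\epsilon$. The only point of this plane fixed by $W_T$ is $z$. The broken line from $s\lambda$ through $z+\epsilon\xi$ to $\lambda$ lies in $Z_{hb}\cap\cN$ and misses $z$. Goodness propagates along it, and the claim is proved.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connected}]
Any path in $A$ lies in $\cU_J$ for large $J$. So it suffices to show that if $g,g'\in\cU_{J-1}$ are joined in $\cU_J$, then they are joined in $\cU_{J-1}$. Both elements have height zero. By Lemma~\ref{lem:height} we may choose a path between them whose maximal height is least, and by Lemma~\ref{lem:lower} this height is zero.

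For $h$ of height zero, put $E(h)=\{w\in W\mid h\ul w\in\cU_{J-1}\}$. By \eqref{eq:chamber}, these are the $w$ for which $d_h$ vanishes on $wC$, or equivalently at one interior point of $wC$.

The set $E(h)$ is non-empty. Indeed, suppose that $d_h$ vanishes at a point of $\Omega$ with standard form $wy$ and type $T$. Then the weights of $\cM_{h\ul w}$ project into the span of the $\alpha_t$ with $t\in T$. So $d_{h\ul w}$ vanishes on $w_TC$, where $w_T$ is the longest element of $W_T$, and hence $ww_T\in E(h)$.

The zero set of $d_h$ is convex, so the chambers $wC$ with $w\in E(h)$ are connected by galleries of such chambers. Thus the elements $h\ul w$ with $w\in E(h)$ lie in a single component $\mathcal C(h)$ of $\cU_{J-1}$.

Suppose that $h$ and $hs$ both have height zero. By Lemma~\ref{lem:local}(b), $E(hs)$ contains an element $w$ with $sw$ longer than $w$. Then $hs\ul w=h\,\ul{sw}$, so $\mathcal C(h)=\mathcal C(hs)$. Following our path gives $\mathcal C(g)=\mathcal C(g')$. These components contain $g$ and $g'$ respectively.
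\end{proof}

\section{Yang--Baxter families}\label{sec:yb}

\begin{definition}
A \emph{Yang--Baxter family} in a group $G$ is a family $(R_\beta)_{\beta\in\Phi}$ of elements of $G$ such that
\[
R_\beta R_\gamma=R_\gamma R_\beta\ \text{ if }(\beta,\gamma)=0,\qquad
R_\beta R_{\beta+\gamma}R_\gamma=R_\gamma R_{\beta+\gamma}R_\beta\ \text{ if }(\beta,\gamma)=-1 .
\]
Its \emph{support} is the set of $\beta$ with $R_\beta\neq1$.
\end{definition}

By the remark on pairs of roots in Section~\ref{sub:km}, these equations say exactly that
\begin{equation}\label{eq:ybaction}
\sigma_i(w,x)=(r_iw,\,R_{w^{-1}\beta_i}\,x)
\end{equation}
defines an action of $\tA$ on $\tW\times G$. For pure $g\in\tA$ we write $g(1,1)=(1,R(g))$. Then $R$ is a homomorphism on the pure subgroup. Each $R(g)$ is given by a word in the $R_\beta^{\pm1}$ which does not depend on the family.

\begin{theorem}\label{thm:yb}
Let $1\neq g\in A$, and suppose that $\iota(g)$ is pure. Then there is a Yang--Baxter family with finite support, in a finitely generated torsion-free nilpotent group, such that $R(\iota(g))\neq1$.
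\end{theorem}

The proof has two steps. We first obtain a family from any nilpotent Lie algebra graded by roots. We then choose the Lie algebra so that it reproduces the action on $X$.

\subsection{Families from nilpotent Lie algebras}

Let $\fl=\bigoplus_{\gamma\in Q}\fl_\gamma$ be a finite dimensional graded nilpotent Lie algebra over $\Q$, such that $\fl_\gamma=0$ unless $\gamma$ is zero or a root of $\fg$. Let $L$ be its group, and put $L_\beta=\exp\fl_\beta$ for $\beta\in\Phi\cup\{0\}$. For $w\in\tW$, let $L_w^+$ and $L_w^-$ be the subgroups given by the roots $\gamma$ with $w\gamma>0$ and with $w\gamma<0$. Put $L_w^{\leq}=L_w^-L_0$.

Each $x\in L$ factors uniquely as $x=bu$ with $b\in L_w^\leq$ and $u\in L_w^+$. For $\beta=w^{-1}\beta_i$, let $k_{w,i}(x)$ be the image of $u$ under the projection homomorphism $L_w^+\to L_\beta$. Define a map of $\tW\times L$ to itself by
\begin{equation}\label{eq:conj}
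\sigma_i(w,x)=(r_iw,\,kxk^{-1}),\qquad k=k_{w,i}(x).
\end{equation}

A finer factorisation will be useful. The subgroup $L_{-\beta}L_0L_\beta$ normalises the two subgroups of $L_w^\pm$ obtained by omitting the roots $\pm\beta$. We can write $x=n_-\,x_\beta\,n_+$ uniquely, with $n_\pm$ in these two subgroups and $x_\beta\in L_{-\beta}L_0L_\beta$. Then $x_\beta=b_1k$ with $b_1\in L_{-\beta}L_0$, and conjugation by $k$ takes $x_\beta$ to $kb_1$. So $k$ can be recovered from $kxk^{-1}$, and $\sigma_i$ is a bijection.

\begin{lemma}\label{lem:conj}
Let $w'w^{-1}$ be written as a reduced word, and apply the corresponding maps $\sigma_i$ to $(w,bu)$. Then the product of the conjugating elements is the element $a$ defined by
\[
u=va,\qquad v\in L_w^+\cap L_{w'}^+,\quad a\in L_w^+\cap L_{w'}^- .
\]
In particular, \eqref{eq:conj} defines an action of $\tA$.
\end{lemma}

\begin{proof}
Assume this for $w'$, and extend the reduced word by $r_i$. The root $\beta=w'^{-1}\beta_i$ then satisfies $w\beta>0$. Write $b=b'y$ with $b'\in L_w^\leq\cap L_{w'}^\leq$ and $y\in L_w^-\cap L_{w'}^+$. The current element is $abv=(ab')(yv)$, and this is its factorisation for $w'$. Since $y$ projects trivially to $L_\beta$, the next conjugating element is the projection $a'$ of $v$. Writing $v=v'a'$, we see that $u=v'(a'a)$ is the factorisation required for $r_iw'$.
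\end{proof}

The map \eqref{eq:conj} depends on the chamber $w$ and not only on the root $\beta$. To remove this dependence, we replace elements of $L$ by paths and pass to their logarithmic derivatives.

\begin{proposition}\label{prop:paths}
There is a Yang--Baxter family with finite support, in a finitely generated torsion-free nilpotent group, with the following property. If $g\in\tA$ is pure and $R(g)=1$, then $g$ fixes every point of $\{1\}\times L$.
\end{proposition}

\begin{proof}
Let $\fl=\fl^1\supseteq\fl^2\supseteq\cdots$ be the lower central series, and put
\[
\fp=\bigoplus_{j\geq1}\fl^jz^j\subseteq\fl[z].
\]
This is again a finite dimensional nilpotent Lie algebra graded by roots, and we use the same notation for the subgroups of its group $P$ as for those of $L$. The group $L$ normalises $P$, and evaluation at $z=1$ maps $P$ onto $L$. Let $\sigma_i$ act on $\tW\times P$ by \eqref{eq:conj}, with the constant conjugating element $k=k_{w,i}(x(1))$. By Lemma~\ref{lem:conj}, this is an action of $\tA$ which lifts the action on $\tW\times L$.

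Let a dot denote $z\,d/dz$. We may compute in a faithful unipotent matrix representation of $L$. For $x=bu\in P_w^\leq P_w^+$, put
\[
\nabla_w(x)=b^{-1}\dot b+\dot uu^{-1}=b^{-1}\dot xu^{-1}\in\fp .
\]
The two summands lie in complementary subalgebras, and $b$ and $u$ can be recovered from them one power of $z$ at a time. So $\nabla_w\colon P\to\fp$ is a polynomial bijection with polynomial inverse.

We compute $\sigma_i$ in these coordinates. Put $\beta=w^{-1}\beta_i$ and $Y=\nabla_w(x)$. Write $x=n_-x_\beta n_+$ as above, and $x_\beta=b_1u_1$ with $b_1\in P_{-\beta}P_0$ and $u_1\in P_\beta$. Then $b=n_-b_1$ and $u=u_1n_+$, and therefore
\[
Y=b_1^{-1}\,(n_-^{-1}\dot xn_+^{-1})\,u_1^{-1},\qquad
b_1^{-1}\dot b_1=Y_{-\beta}+Y_0,\qquad\dot u_1u_1^{-1}=Y_\beta .
\]
The last two equations determine $b_1$ and $u_1$ from $Y$ and $\beta$ alone. They therefore also determine $k=u_1(1)$ and the factorisation
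\[
kx_\beta k^{-1}=b_2u_2,\qquad b_2\in P_\beta P_0,\quad u_2\in P_{-\beta}.
\]
Since $k$ is constant and normalises the subgroups containing $n_\pm$, we obtain
\[
\nabla_{r_iw}(kxk^{-1})=b_2^{-1}k\,(n_-^{-1}\dot xn_+^{-1})\,k^{-1}u_2^{-1}=cYc^{-1},
\qquad c=b_2^{-1}kb_1=u_2ku_1^{-1}.
\]
Thus $R_\beta(Y)=cYc^{-1}$ is a polynomial bijection of $\fp$ which depends only on $\beta$. In the coordinates $\nabla_w$, our action takes the form \eqref{eq:ybaction}. So the $R_\beta$ form a Yang--Baxter family of bijections of $\fp$. If $\fl_\beta=\fl_{-\beta}=0$ then $c=1$, so the support is finite. If $R(g)=1$, then $g$ fixes $\{1\}\times P$ pointwise, and hence also $\{1\}\times L$.

It remains to identify the group generated by the $R_\beta$. The construction is compatible with passing to $\fl/\fl^j$. So modulo $\fl^{j+1}[z]$, the difference $cYc^{-1}-Y$ depends only on $Y$ modulo $\fl^j[z]$. In suitable linear coordinates $y_1,y_2,\ldots$ on $\fp$, each $R_\beta$ therefore has the form
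\[
y_l\mapsto y_l+p_{\beta,l}(y_1,\ldots,y_{l-1})
\]
for polynomials $p_{\beta,l}$. Choose positive degrees for the $y_l$ in turn, so that $\deg y_l>\deg p_{\beta,l}$ for all $\beta$. The group then acts faithfully, by unitriangular matrices, on the polynomials of degree at most $\max_l\deg y_l$. It is thus torsion-free and nilpotent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:yb}}

Suppose that $R(\iota(g))=1$ for every family given by Proposition~\ref{prop:paths}. We will show that
\begin{equation}\label{eq:levelwise}
(gu)_0=\tau_{\iota(g)}(u_0)\qquad\text{for all }u\in X .
\end{equation}
This implies that $f_0g\in\cO_{\leq0}$. The same argument applies to $g^{-1}$. By Theorem~\ref{thm:monoid}, both $g$ and $g^{-1}$ then lie in $A^+$, and so $g=1$, a contradiction.

Let $n$ be the word length of $\iota(g)$, so that $(gu)_0$ depends only on the terms $u_j$ with $|j|\leq n$. Fix $l\geq1$ and put $\Lambda=\Q[q]/(q^l)$. Let $\fl'\subseteq\fg\otimes\Lambda[\theta]$ be spanned by the subspaces
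\[
\fg_\gamma\otimes q^j\theta^m,\qquad j\geq\max\{1,|\hgt\gamma|\},\quad m\leq2nj,
\]
where $\hgt\gamma$ is the sum of the coordinates of $\gamma$. This is a finite dimensional subalgebra. Let $\fl=\fl'\rtimes\Q\partial_\theta$, where the derivation $\partial_\theta$ has degree $0\in Q$. Then $\fl$ is nilpotent and graded by roots. The element $\phi=\exp\partial_\theta\in L_0$ satisfies $\phi^{-1}x(\theta)\phi=x(\theta-1)$ for $x\in\exp\fl'$.

Let $E_w\subseteq L$ be the set of elements $x=x_-\phi\,x_+$ with $x_\pm\in L_w^\pm$. For $h\in\tA$ with image $w\in\tW$, define $\ev_h\colon E_w\to U(\Lambda)^\Z$ by evaluating $\theta$ at the integers:
\[
\ev_h(x)_{2j}=\tau_h(x_+(j)),\qquad\ev_h(x)_{2j+1}=\omega\tau_h(x_-(j)).
\]
Put $\beta=w^{-1}\beta_i$, and write $x_\pm=v_\pm a_\pm$, where $a_\pm$ is the projection of $x_\pm$ to $L_{\pm\beta}$. Then $k_{w,i}(x)=a_+$, and
\[
a_+xa_+^{-1}=\big(a_+v_-\big)\,\phi\,\big(a_-(\theta-1)\,v_+\big).
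\]
So $\sigma_i$ maps $E_w$ bijectively onto $E_{r_iw}$. The terms $2j$ and $2j+1$ of $\ev_{\sigma_ih}(a_+xa_+^{-1})$ are
\[
\tau_i\tau_h(a_-(j-1))\cdot\tau_i\tau_h(v_+(j))\qquad\text{and}\qquad
\omega\tau_i\tau_h(a_+(j))\cdot\omega\tau_i\tau_h(v_-(j)).
\]
Since $\omega$ is an involution commuting with $\tau_i$, these are the corresponding terms of $\Sigma_{r_i}(\ev_h(x))$. Hence $\ev_{\sigma_ih}\circ\sigma_i=\sigma_i\circ\ev_h$, and by induction $\ev_h\circ h=h\circ\ev_1$ on $E_1$ for all $h\in\tA$.

Given $u\in X$, let $u^q$ be the sequence obtained by multiplying each $\fg_\gamma$-coordinate by $q^{\hgt\gamma}$. By Lagrange interpolation there is $x\in E_1$ such that $\ev_1(x)$ agrees with $u^q$ in the terms with $|j|\leq n$. By Proposition~\ref{prop:paths}, $\iota(g)$ fixes $x$. Therefore
\[
(gu^q)_0=\ev_{\iota(g)}(x)_0=\tau_{\iota(g)}(u_0^q)\qquad\text{in }U(\Lambda).
\]
Each coordinate of either side is the reduction modulo $q^l$ of a polynomial in $q$ which does not depend on $l$. As $l$ is arbitrary, these polynomials are equal. Setting $q=1$ gives \eqref{eq:levelwise}. \qed

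\section{Residual properties and orderability}\label{sec:main}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Every Artin group $\AG$ has a normal subgroup $A_0$ of finite index, containing the pure Artin group, which is residually $p$ for every prime $p$.
\end{theorem}

We derive its consequences first.

\begin{corollary}\label{cor:order}
Every Artin group is virtually bi-orderable. There is an integer $k\geq1$, depending only on $\G$, such that $g^n=h^n$ with $n\neq0$ implies $g^k=h^k$. If $g$ has infinite order and $g^a$ is conjugate to $g^b$, then $|a|=|b|$.
\end{corollary}

\begin{proof}
By a theorem of Rhemtulla \cite{Rhe73}, a group which is residually $p$ for infinitely many primes is bi-orderable. So $A_0$ is bi-orderable, and in particular roots in $A_0$ are unique. Let $k$ be the index of $A_0$. If $g^n=h^n$, then $g^k$ and $h^k$ are elements of $A_0$ with the same $n$th power, so they are equal.

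Now let $xg^ax^{-1}=g^b$, where we may assume $ab\neq0$. Put $y=g^k\in A_0$. Then $x^k\in A_0$ conjugates $y^{a^k}$ to $y^{b^k}$. For a prime $p$ not dividing $ab$, pass to a finite $p$-quotient of $A_0$ in which $y\neq1$. There $x^k$ normalises $\langle y\rangle$ and acts on it by an automorphism of $p$-power order, so $a^k\equiv b^k\pmod p$. This holds for infinitely many $p$, and hence $a^k=b^k$.
\end{proof}

\begin{corollary}\label{cor:aut}
Every Artin group is residually finite and Hopfian. The group $\Aut(\AG)$ is virtually residually $p$ for each prime $p$, and is virtually torsion-free.
\end{corollary}

\begin{proof}
A virtually residually $p$ group is residually finite, and finitely generated residually finite groups are Hopfian. If a finitely generated group is virtually residually $p$, then so is its automorphism group \cite{Lub80}. Finally, a group which is residually $p$ for two different primes is torsion-free.
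\end{proof}

\subsection{A subgroup of the Coxeter group}

The next lemma provides one subgroup of $\tW$ which serves for all primes. Its proof adapts the embedding of \cite{HW10}.

\begin{lemma}\label{lem:coxeter}
There is a normal subgroup $N$ of finite index in $\tW$ such that the following holds for every prime $p$. The group $N$ is residually $p$. For every finite set $\cB\subseteq\Phi$ there is a subgroup $N'$ of $p$-power index in $N$, normal in $\tW$, such that
\begin{enumerate}[(a)]
\item distinct roots of $\cB$ lie in distinct $N'$-orbits, and
\item if $\beta,\gamma\in\cB$, $\nu\in N'$ and $|(\beta,\nu\gamma)|\leq1$, then $(\beta,\gamma)=(\beta,\nu\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the walls $H_\beta=H_{-\beta}$ in the interior of the Tits cone of $\tW$. Two distinct walls $H_\beta,H_\gamma$ \emph{cross} if they intersect, which happens exactly when $|(\beta,\gamma)|\leq1$. Two disjoint walls \emph{osculate} if no third wall separates them. Caprace's strong parallel wall theorem \cite{Cap06} says that disjoint walls which are far enough apart are separated by a third wall. So there are only finitely many $\tW$-orbits of crossing or osculating pairs.

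Choose $n\geq5$ so large that every such pair satisfies $|(\beta,\gamma)|<n/2$ and $\beta\not\equiv\pm\gamma\pmod{nQ}$. Let $N$ be the kernel of $\tW\to GL(Q/nQ)$, and write $[H]$ for the $N$-orbit of a wall $H$.

Let $G$ be the right-angled Artin group with a generator $y_{[H]}$ for each orbit, in which two generators commute when their orbits contain a pair of crossing walls. By the choice of $n$, crossing walls give distinct generators, and osculating walls give distinct generators which do not commute. The group $G$ is residually torsion-free nilpotent \cite{DK92}, and so it is residually $p$ for all $p$ \cite{Gru57}.

No element of $N$ sends a root to its negative, so we can choose an $N$-invariant positive side for each wall. A gallery then spells a word in $G$, with a letter $y_{[H]}^{\pm1}$ for each crossing of a wall $H$. The walls through a face of codimension two give commuting generators, and a loop around the face crosses each of them once in each direction. So the value of the word depends only on the ends of the gallery. Let $\pi(c)$ be this value for galleries from a fixed chamber $c_0$ to $c$. Then $\pi(\nu)=\pi(\nu c_0)$ defines a homomorphism $\pi\colon N\to G$, and $\pi(\nu c)=\pi(\nu)\pi(c)$.

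Suppose that a minimal gallery crosses $H$ and later crosses a wall $H'$ disjoint from $H$. By inserting separating walls for as long as possible, we find walls
\begin{equation}\label{eq:chain}
H=H_0,\ H_1,\ \ldots,\ H_l=H'
\end{equation}
which it crosses in this order, and such that consecutive ones osculate. Consecutive letters in this chain are distinct and do not commute. In particular, any two occurrences of the same generator are separated by a letter which does not commute with it. So a minimal gallery spells a reduced word in $G$. Hence $\pi$ is injective, and $N$ is residually $p$.

For a wall $H$ put $y_H=\pi(c)\,y_{[H]}\,\pi(c)^{-1}$, where $c$ is any chamber with a facet in $H$. This does not depend on $c$, because a wall separating two such chambers equals or crosses $H$. We have $y_{\nu H}=\pi(\nu)y_H\pi(\nu)^{-1}$ for $\nu\in N$.

\textbf{Claim}: $y_H$ and $y_{H'}$ commute if and only if $H$ and $H'$ are equal or cross.

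If the walls cross, we compute both elements using chambers around a face of codimension two in $H\cap H'$, and see that they commute. If they are disjoint, take a minimal gallery which crosses $H$ first and $H'$ last. It spells $y^{\pm1}u\,y'^{\pm1}$, where $y=y_{[H]}$ and $y'=y_{[H']}$. We must show that $y$ does not commute with $uy'u^{-1}$.

Shuffle commuting letters so as to write $u=u_1u_2$, where $u_2$ is as long as possible subject to all its letters commuting with $y'$. Then $u_1y'u_1^{-1}$ is a reduced word for $uy'u^{-1}$. The letters of $H_1,\ldots,H_{l-1}$ in \eqref{eq:chain} stay in $u_1$. So this reduced word involves $y_{[H_1]}$, which does not commute with $y$. The centraliser of $y$ is generated by the generators commuting with $y$ \cite{Ser89}, and the claim follows.

Now fix $p$ and $\cB$. Choose a finite $p$-quotient of $G$ in which $[y_{H_\beta},y_{H_\gamma}]\neq1$ for all $\beta,\gamma\in\cB$ with disjoint walls. Let $N'$ be the intersection of the $\tW$-conjugates of the kernel of the resulting map from $N$. It has $p$-power index in $N$.

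Let $\beta,\gamma\in\cB$ and $\nu\in N'$, and suppose that $H_\beta$ and $\nu H_\gamma$ are equal or cross. Then $y_{H_\beta}$ and $y_{H_\gamma}$ commute in the quotient, so $H_\beta$ and $H_\gamma$ are equal or cross. If $\beta=\nu\gamma$, then $\beta\equiv\gamma\pmod{nQ}$, and the choice of $n$ gives $\beta=\gamma$. This proves (a). In the situation of (b), we have $|(\beta,\gamma)|\leq2$ and $(\beta,\gamma)\equiv(\beta,\nu\gamma)\pmod n$. Since $n\geq5$, the two numbers are equal.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $A_0$ be the preimage of $N$ under $A\to\tA\to\tW$. It is normal, has finite index and contains the pure Artin group. Fix a prime $p$ and an element $1\neq g\in A_0$. If $g$ has non-trivial image in $N$, then we are done by Lemma~\ref{lem:coxeter}.

So suppose that $\iota(g)$ is pure. Finitely generated torsion-free nilpotent groups are residually $p$ \cite{Gru57}. Hence Theorem~\ref{thm:yb} gives a Yang--Baxter family $(R_\beta)$ with finite support, in a finite $p$-group $G$, such that $R(\iota(g))\neq1$. Let $\cB_0$ be a finite set of roots containing the support and all the roots in a word for $R(\iota(g))$. Apply Lemma~\ref{lem:coxeter} to
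\[
\cB=\cB_0\cup\{r_\beta\gamma\mid\beta,\gamma\in\cB_0\}.
\]
Call a root \emph{active} if it lies in $N'\cB_0$. Define
\[
\bar R_{\nu\beta}=R_\beta\quad(\nu\in N',\ \beta\in\cB_0),\qquad\bar R_\gamma=1\quad(\gamma\text{ not active}).
\]
By Lemma~\ref{lem:coxeter}(a), this is well defined, and $\bar R_\beta=R_\beta$ for all $\beta\in\cB$.

We check that $\bar R$ is a Yang--Baxter family. An equation with at most one active root holds trivially. If two active roots are orthogonal, then their representatives in $\cB_0$ are orthogonal by Lemma~\ref{lem:coxeter}(b), so the required commutation holds.

Now let $(\beta,\gamma)=-1$, and suppose that two of the roots $\beta,\beta+\gamma,\gamma$ are active. The third is obtained by reflecting one of these two in the other. Perform the same reflection on their representatives in $\cB_0$, which have the same inner product by Lemma~\ref{lem:coxeter}(b). This gives a triple $\beta',\beta'+\gamma',\gamma'$ in $\cB$ with $(\beta',\gamma')=-1$. Since $N'$ is normal in $\tW$, corresponding members of the two triples lie in the same $N'$-orbit. So the equation for $\bar R$ on the first triple is the equation for $R$ on the second, and it holds.

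The family $\bar R$ is $N'$-invariant, so \eqref{eq:ybaction} defines an action of $\tA$ on the finite set $(\tW/N')\times G$. The subgroup $A_0$ acts through
\[
G^{\,\tW/N'}\rtimes(N/N'),
\]
which is a finite $p$-group. Finally, $g$ moves the point $(1,1)$, because $\bar R(\iota(g))=R(\iota(g))\neq1$. \qed

\end{document}
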